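# The simple type conjecture and the finite symmetries of K3 surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Seiberg–Witten simple type conjecture for all closed oriented smooth 4-manifolds with $b^+\ge2$. An equivariant form of the proof shows that every finite group of diffeomorphisms of the K3 surface acts faithfully on homology. It also shows that infinitely many exotic K3 surfaces admit no nontrivial smooth finite group action.

## 1. Introduction

Chen and Kwasik [CK2] constructed exotic K3 surfaces with fewer symmetries than the standard one. Their results on smooth actions rest on the action on homology, and leave homologically trivial actions of odd prime order untouched. The difficulty is that the usual gauge-theoretic obstructions show that some moduli space of invariant monopoles has dimension *at least* zero. We need a bound in the other direction. For the trivial group, that bound is the simple type conjecture [KM, §1.6].

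Regard the Seiberg–Witten invariant as a function $SW_{X,\mathfrak s}$ on $\mathbb A(X)=\mathbb Z[U]\otimes\Lambda^*(H_1(X)/\mathrm{Tors})$.

**Theorem A.** *Let $X$ be a closed connected oriented smooth 4-manifold with $b^+\ge2$. Then $SW_{X,\mathfrak s}(Ua)=0$ for all $\mathfrak s$ and all $a\in\mathbb A(X)$. In particular, if the ordinary Seiberg–Witten invariant of $\mathfrak s$ is nonzero, then $c_1(\mathfrak s)^2=2\chi(X)+3\sigma(X)$.*

Simple type was known for symplectic manifolds (Taubes [T]) and other special families. Kato, Nakamura and Yasui [KNY] proved a mod 2 version under a condition on the cohomology ring. With Kishimoto [KKNY], they obtained dimension bounds for mod $p^r$ basic classes.

**Theorem B.** *Every finite group of diffeomorphisms of the K3 surface acts faithfully on $H^2(K3;\mathbb Z)$.*

This answers Edmonds' question [Ki, Problem 4.124(B)]. It was known for holomorphic actions, for involutions (Matumoto [M], Ruberman [R]) and for symplectic actions (Chen–Kwasik [CK1]). Order 3 is treated in [Kim]. Not every smooth action preserves a complex structure [Ba2].

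**Theorem C.** *There are infinitely many pairwise non-diffeomorphic smooth manifolds homeomorphic to K3 that have no diffeomorphism of finite order other than the identity. Every Riemannian metric on them has trivial isometry group.*

Raymond and Schultz asked whether a closed simply connected manifold can have no finite symmetry. Theorem C answers this in the smooth category. The closest earlier results are Puppe's 6-manifolds without orientation-preserving symmetries and Kreck's non-smoothable examples; see [BK] for an account.

**Method.** We study $U(2)$ monopoles with two spinors. A circle acts on the moduli space, and its fixed sets are products of two Seiberg–Witten moduli spaces. Along the square of a $d$-dimensional moduli space, the normal bundle has complex rank $d$. If $d>0$, localization gives a pole that nothing can cancel.

Two points make this work. Lemma 3.1 isolates a part of the moduli space with an Uhlenbeck compactification. Lemma 4.2 disposes of the fixed sets in lower strata without any gluing theory.

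The circle action is modelled on the $PU(2)$ monopole program of Pidstrigach–Tyurin, Okonek–Teleman and Feehan–Leness (see [FL]). The large perturbation is Taubes' [T]. The algebraic analogue is torus localization on Quot schemes of surfaces [OP].

## 2. Conventions

Throughout, $X$ is closed, connected and oriented, with $b^+\ge2$. We treat two cases at once.

* **Case I.** $G=\{1\}$ and the coefficient field is $\mathbb Q$.
* **Case II.** $G=\mathbb Z/p$ with $p$ an odd prime, and the coefficient field is $\mathbb F_p$. The manifold $X$ is simply connected. The action is smooth and effective, has a fixed point, and is trivial on $H^+(X)$.

Fix an invariant metric, a homology orientation, and an equivariant spin$^c$ structure $\mathfrak s$ with spinor bundles $W^\pm$. In Case II, each invariant class in $H^2(X;\mathbb Z)$ has $p$ *lifts* to an equivariant line bundle. These differ by characters of $G$.

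For an equivariant line bundle $L$, let $\mathcal B(L)$ be the space of irreducible $G$-invariant configurations for $\mathfrak s\otimes L$, modulo invariant gauge transformations. Let $\mathcal M(L)\subset\mathcal B(L)$ be the Seiberg–Witten moduli space. Define two virtual representations of $G$:

* $D(L)$ is the Dirac index of $\mathfrak s\otimes L$.
* $a(L)$ is minus the index of $d^*\oplus d^+:\Omega^1(L)\to\Omega^0(L)\oplus\Omega^+(L)$.

In Case II we have $a(1)=1+b^+$ and $\mathcal B(L)\simeq\mathbb{CP}^\infty$. The moduli space has dimension
$$2n(L)=2\dim D(L)^G-(1+b^+).$$
Put $\overline{SW}(L)=\langle U^{n(L)},[\mathcal M(L)]\rangle$, and call $L$ *basic* if this is nonzero mod $p$. We use the following known facts; see the finiteness, localization and connected sum theorems of [Ba1].

**(F1)** Only finitely many $L$ are basic.

**(F2)** If an invariant class $B$ has formal dimension zero, then $SW(\mathfrak s\otimes B)\equiv\sum c_L\overline{SW}(L)\pmod p$, summed over the lifts $L$ of $B$. Moreover $c_L\not\equiv0$ when $n(L)=0$.

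**(F3)** Blow up a fixed point or a free orbit, and extend the equivariant spin$^c$ structure in any way. Then $n$ does not increase. If $n$ remains nonnegative, $\overline{SW}$ mod $p$ is unchanged up to sign.

Cohomology of locally compact spaces means sheaf cohomology.

## 3. The equations

Fix an equivariant line bundle $\Delta$ and an integer $\kappa$. We consider all rank two Hermitian bundles $E$ with $c_1(E)=c_1(\Delta)$ and $c_2(E)\le\kappa$. The *level* of $E$ is $\kappa-c_2(E)$.

Let $\mathfrak h$ be the bundle of traceless Hermitian endomorphisms of $W^+$. For a unitary connection $A$ on $E$, the Weitzenböck formula reads
$$D_A^*D_A=\nabla_A^*\nabla_A+F(A)+R_0 .$$
Here $F(A)$, a section of $\mathfrak h\otimes\mathrm{Herm}(E)$, is Clifford multiplication by $F_A^+$, and $R_0$ is a fixed endomorphism of $W^+$.

For a pair $\Phi=(\Phi_1,\Phi_2)$ of sections of $W^+\otimes E$, let $\mu(\Phi)$ be the projection of $\Phi_1\Phi_1^*+\Phi_2\Phi_2^*$ to $\mathfrak h\otimes\mathrm{Herm}(E)$. The equations are
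$$D_A\Phi_1=D_A\Phi_2=0,\qquad F(A)=\mu(\Phi)-\eta\otimes1_E. \tag{1}$$
We take $\eta=r\omega+\eta_0$, where $\omega\in C^\infty(\mathfrak h)$ corresponds to a nonzero self-dual harmonic form and $r$ is large. The term $\eta_0$ is invariant, has $|\eta_0|\le1$, and is generic, so that all $\mathcal M(L)$ are regular and compact.

We divide by the full $U(2)$ gauge group. The real index is $8c_2-4c_2+\text{const}$, so **it drops by 4 with each level**. The determinant line is orientable by Donaldson [D, §3], since the Dirac part is complex.

Call $(A,\Phi)$ *admissible* if the section $\Phi_1\wedge\Phi_2$ of $W^+\otimes W^+\otimes\det E$ is not identically zero. Then the components of $\Phi$ span $E$ on an open set, so the gauge stabilizer is trivial.

Call $(A,\Phi)$ *split* if $A$ preserves a splitting $E=L_1\oplus L_2$ with $\Phi_i$ in $W^+\otimes L_i$. A split solution of (1) is a pair of Seiberg–Witten solutions.

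### 3.1 A gap in the size of the spinor

**Lemma 3.1.** *There is a constant $c$ such that the following holds for all large $r$ and at all levels. Split solutions satisfy $\|\Phi\|_{L^2}^2<cr$. Every solution with $\|\Phi\|_{L^2}^2\le cr$ is admissible and satisfies the strict inequality.*

*Proof.* Split solutions satisfy $|\Phi|^2\le Cr$ by the usual maximum principle.

Put $N=\|\Phi\|_{L^2}^2$ and $F=F(A)$. Integrating the Weitzenböck formula gives
$$\|\nabla_A\Phi\|^2+\int\langle F,F+\eta\otimes1\rangle\le CN .$$
The integral of $\langle F,\omega\otimes1\rangle$ depends only on $c_1(E)$. Hence
$$\|\nabla_A\Phi\|^2+\|F\|^2\le C(N+r). \tag{2}$$
By the Kato and Sobolev inequalities, $\|\Phi\|_{L^4}^2\le C_2(N+r)$.

Consider a point where $\eta=\mathrm{diag}(y,-y)$ with $y>0$. In this basis of $W^+$, write $\Phi=(\alpha,\beta)$ with $\alpha,\beta:\mathbb C^2\to E$. The first row of $F$ is
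$$\big(\tfrac12(\alpha\alpha^*-\beta\beta^*)-y,\ \ \alpha\beta^*\big).$$
Suppose $\|F\|_{op}\le y/2$. Then $\alpha\alpha^*\ge y$, so the square matrix $\alpha$ is invertible and $\Phi_1\wedge\Phi_2\neq0$. It follows that $\|\beta\|_{op}\le\sqrt y/2$ and $\alpha\alpha^*\le13y/4$. Thus $|\Phi|^2\le7y$.

Let $\Omega$ be the set of all other points. Then
$$N\le C_1r+C_2(N+r)\operatorname{vol}(\Omega)^{1/2}.$$
For $\delta>0$ and $r\ge2/\delta$, inequality (2) gives
$$\operatorname{vol}\Omega\le\operatorname{vol}\{|\omega|<\delta\}+C(N+r)/(\delta r)^2 .$$

Fix $c>2C_1+1$, large enough for the split solutions. The zero set of $\omega$ has measure zero. Choose $\delta$ small and then $r$ large. Now $N\le cr$ implies $C_2\operatorname{vol}(\Omega)^{1/2}\le\frac12$ and $\Omega\ne X$. So $N\le(2C_1+1)r$ and the solution is admissible. ∎

Fix such an $r$. Let $T=S^1$ act by $(\Phi_1,\Phi_2)\mapsto(\Phi_1,t^{-1}\Phi_2)$, and put $\Gamma=T\times G$.

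If some $t\neq1$ fixes an admissible gauge class, the compensating gauge transformation is parallel with eigenvalues $1$ and $t$. So $T$ acts semifreely, and its fixed points are the split configurations. At a $\Gamma$-fixed point, $G$ lifts uniquely to $E$ preserving $(A,\Phi)$. The resulting pair $(L_1,L_2)$ of equivariant bundles is the *type* of the fixed point.

### 3.2 Perturbations

We use $L^2_6$ configurations, so the equations take values in $L^2_5$. For a smooth section $\sigma$ of $(W^+\otimes\mathbb C^2)^*$, define a section of $E$ by
$$\psi_\sigma=(\nabla_A^*\nabla_A+1)^{-1}\sigma(\Phi).$$
An *elementary perturbation* adds $w\otimes\psi_\sigma$ to the Dirac equations, or $\xi\otimes\psi_\sigma\psi_\sigma^*$ to the curvature equation. Here $w\in C^\infty(W^-\otimes\mathbb C^2)$ and $\xi\in C^\infty(\mathfrak h)$. These maps are smooth and gauge equivariant, with compact derivative.

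**Lemma 3.2.** *At an admissible configuration, the $\psi_\sigma$ span every fibre of $E$. Hence the values of elementary perturbations span a dense subspace of the target.*

*Proof.* Suppose $e\in E_x$ is orthogonal to all $\psi_\sigma(x)$. The integrable section $\gamma=(\nabla_A^*\nabla_A+1)^{-1}(e\delta_x)$ is then orthogonal to every $\sigma(\Phi)$, so it vanishes on an open set. Unique continuation on $X\setminus\{x\}$ gives $\gamma=0$, and so $e=0$. The second claim follows by polarization. ∎

A *thickening* is a finite-dimensional real $\Gamma$-module $V$, with $T$-weights in $\{0,\pm1\}$, together with an equivariant linear map to the span of the elementary perturbations. Every element of that span lies in the image of a thickening. We enlarge thickenings by direct sum.

Given $V$, choose thickenings $V_1,V_2,\dots$ that contain all elementary perturbations with $\sigma,w,\xi$ in fixed countable dense sets. Let $\mathcal P$ be the Hilbert sum of $V$ and the $V_n$. Scale the norms so rapidly that elements of the unit ball are series of elementary perturbations whose data $\sigma,w,\xi$ are uniformly summable in each $C^j$ norm.

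### 3.3 Compactness

**Lemma 3.3.** *Let $(A_n,\Phi_n)$ solve the equations perturbed by $\mathfrak p_n\to\mathfrak p$ in $\mathcal P$, with $\|\Phi_n\|_{L^2}$ bounded. Then the $\Phi_n$ are uniformly bounded. Modulo bundle isomorphisms, a subsequence of constant level converges smoothly off a finite set to a $\mathfrak p$-solution defined on all of $X$. The limit has level at least that of the subsequence. If the levels are equal, the convergence is smooth on $X$.*

*Proof.* Let $\psi=(\psi_\sigma)$ collect the sections occurring in the perturbation. Kato's inequality gives $|\psi|\le C(d^*d+1)^{-1}|\Phi|$, so $\psi$ is bounded in $L^8$. Since $\langle\mu(\Phi)\Phi,\Phi\rangle\ge0$, we have
$$\tfrac12d^*d|\Phi|^2\le C(1+|\psi|^2)|\Phi|^2+C(|\psi|+|\nabla_A\psi|)|\Phi|,$$
$$\tfrac12d^*d|\psi|^2\le C|\Phi||\psi|-|\nabla_A\psi|^2 .$$
Thus $u=|\Phi|^2+|\psi|^2$ satisfies $d^*du\le C(1+|\psi|^2)u$, with potential bounded in $L^4$. Moser iteration bounds $\sup u$. So $F_A^+$ is uniformly bounded. By Chern–Weil theory, $\|F_A\|_{L^2}$ and the level are bounded.

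The rest is Uhlenbeck's argument [DK, §4.4]. Off a finite set there are local Coulomb gauges in which $A_n$ is small in $L^2_1$. The bound on $F^+$ gives interior $L^q_1$ bounds for all $q<\infty$. The elliptic equations for $(A,\Phi,\psi)$ then bound all derivatives, and the local limits patch together.

At a puncture, the limit has $L^2$ curvature, so it extends as an $L^2_1$ connection [U, Theorem 2.1]. The bounded sections $\Phi$ and $\psi$ satisfy their equations weakly across the puncture. The same bootstrapping makes the extension smooth.

Finally, $F^+$ does not concentrate. So the drop in $c_2$ equals the lost energy divided by $8\pi^2$, and $c_1$ is unchanged. ∎

Let $\mathcal U$ be the set of pairs $(\mathfrak p,[A,\Phi])$, where $[A,\Phi]$ is an admissible $\mathfrak p$-solution of any level. **We do not record the positions of bubbles.**

Give $\mathcal U$ the coarsest topology for which $\mathfrak p$, $\|\Phi\|_{L^2}$ and the $L^1$-valued maps $\langle\psi_\sigma,\psi_{\sigma'}\rangle$ and $\langle\nabla_A\psi_\sigma,\psi_{\sigma'}\rangle$ are continuous. Here $\sigma,\sigma'$ run over a countable dense set. By Lemma 3.2 these data determine $(E,A,\Phi)$ up to isomorphism, so $\mathcal U$ is metrizable.

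The data converge along the subsequences of Lemma 3.3. Therefore every convergent sequence in $\mathcal U$ has a subsequence that converges to the same limit in the sense of that lemma. It follows that:

* each level carries its usual topology, and the union of the levels $\ge\ell$ is closed;
* the part of $\mathcal U$ over a compact subset of $\mathcal P$ is locally compact, and locally has finitely many levels.

## 4. Localization

Let $\mathcal Z\subset\mathcal U$ be the part lying over $V$. It is a locally compact $\Gamma$-space. Let $\mathcal Z^{reg}$ be the open set of level zero points where the linearization, including the $V$ directions, is onto. This is an oriented manifold.

By Lemmas 3.1 and 3.3, the set
$$Z=\{\mathfrak p=0,\ \|\Phi\|^2_{L^2}\le cr\}\subset\mathcal Z$$
is compact, and is open in $\{\mathfrak p=0\}$. Put $R=H^*(B\Gamma)$.

**Lemma 4.1.** *Let $\beta\in H^*_{\Gamma,c}(\mathcal Z^{reg})$, and let $e\in R$ have even degree. If the image of $\beta$ in $H^*_{\Gamma,c}(\mathcal Z)$ is divisible by $e$, then so is $\int\beta\in R$.*

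*Proof.* Approximate $E\Gamma$ by a product $S$ of high-dimensional odd spheres, so that $S/\Gamma$ is a closed oriented manifold. Put $Y=\mathcal Z\times_\Gamma S$ and $n=\dim Y^{reg}$. We claim that $\int$ vanishes on the kernel of $H^n_c(Y^{reg})\to H^n_c(Y)$.

For an equivariant map $s:S\to\mathcal P$, let $Y_s$ be the quotient by $\Gamma$ of the space of triples $(u,v,[A,\Phi])$. Here $u\in S$, $v\in V$, and $[A,\Phi]$ is an admissible $(v+s(u))$-solution.

Since $\Gamma$ acts freely on $S$, Lemma 3.2 and the Sard–Smale theorem give maps $s_j\to0$ for which every level of $Y_j=Y_{s_j}$ is regular. Level zero is then an oriented $n$-manifold. Its complement has cohomological dimension at most $n-4$. So integration is well defined on $H^n_c(Y_j)$.

The union $\hat Y=Y\cup\bigcup_jY_j$, viewed over $\{0\}\cup\{1/j\}$, is locally compact. A class in $H^n_c(Y^{reg})$ is a finite combination of point classes. By the implicit function theorem, $\hat Y$ is a product near each of these points. So the class extends to $\hat\beta\in H_c^n(\hat Y)$, with the same integral on $Y_j$ for large $j$.

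If $\hat\beta|_Y=0$, then $\hat\beta$ comes from $\bigoplus_jH^n_c(Y_j)$, and so vanishes on $Y_j$ for large $j$. This proves the claim.

Thus $\int$ extends to a linear functional on $H^n_c(Y)$. Poincaré duality on $S/\Gamma$ turns it into an $H^*(S/\Gamma)$-linear map $H^*_c(Y)\to H^*(S/\Gamma)$ that extends fibre integration. Taking $S$ highly connected proves the lemma. ∎

Abelian connections with bounded $F^+$ do not bubble. So the fixed points of a given type form an open and closed subset $\mathcal W=\mathcal W(L_1,L_2)$ of $\mathcal Z^\Gamma$. Only finitely many types meet $Z$, and
$$\mathcal W\cap Z=\mathcal M(L_1)\times\mathcal M(L_2).$$
Let $\mathcal B_{12}\subset\mathcal B(L_1)\times\mathcal B(L_2)$ be the open set of admissible pairs. Then $\mathcal W$ is the zero set of a Fredholm section over $V^\Gamma\times\mathcal B_{12}$. The set $\mathcal W^\circ$ of transverse zeros of this section is an oriented manifold containing $\mathcal W\cap Z$. This holds at every level.

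**Lemma 4.2.** *A cycle in $\mathcal M(L_1)\times\mathcal M(L_2)$ that bounds in $\mathcal B_{12}$ bounds in $\mathcal W^\circ$, once $V$ is large enough.*

*Proof.* Let $K\subset\mathcal B_{12}$ be a compact set carrying the null-homology. By Lemma 3.2, choose a finite $G$-invariant set of $\sigma$'s, each involving only one $\Phi_i$, such that the $\psi_\sigma$ span both $L_i$ everywhere, for all configurations near $K$.

Let $\mathcal Q$ be the Hilbert space of $\Gamma$-invariant systems of $L^2_5$ coefficients $(w_\sigma,\xi_\sigma)$. An invariant error term $(y_i,\xi_i)$ in the equations for $L_i$ is produced by
$$w_\sigma=\frac{y_i\,\overline{\psi_\sigma}}{\sum|\psi_{\sigma'}|^2},\qquad\xi_\sigma=\frac{\xi_i}{\sum|\psi_{\sigma'}|^2},$$
where $\sigma,\sigma'$ run over those involving $\Phi_i$.

So over a neighbourhood of $K$, the solutions with parameter in $\mathcal Q$ form a Hilbert manifold $\mathcal N$, and the projection $\pi:\mathcal N\to\mathcal Q$ is Fredholm. The formulas give a continuous lift $\iota:K\to\mathcal N$, with $\pi\iota=0$ at unperturbed solutions.

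Choose a finite-dimensional space $\mathcal Q_0$ of smooth coefficients that is transverse to $\pi$ along $\iota(K)$. Then $\mathcal N\to\mathcal Q/\mathcal Q_0$ is a submersion near $\iota(K)$. Choose a larger finite-dimensional space $\mathcal Q_1$ of smooth coefficients, so that orthogonal projection onto $\mathcal Q_1$ moves the compact set $\pi\iota(K)$ very little.

Lift the resulting short segments in $\mathcal Q/\mathcal Q_0$ horizontally. This deforms $\iota$ into the transverse part of $\pi^{-1}(\mathcal Q_1)$, and it fixes the unperturbed solutions. Now take $V\supset\mathcal Q_1$. ∎

**The class $x$.** Fix an invariant connection $a_0$ on $\Delta$. Identify $\det E$ with $\Delta$ so that $\det A-a_0$ is coclosed. This identification is unique up to the group $\mathcal G_0$ of harmonic maps $X\to S^1$. The harmonic part of $\det A-a_0$ and the section $\Phi_1\wedge\Phi_2$ define a $\Gamma$-map
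$$\mathcal Z\to\Big(H^1(X;i\mathbb R)\times\big(L^2(W^+\otimes W^+\otimes\Delta)\setminus0\big)\Big)/\mathcal G_0 ,$$
with $T$ acting trivially on the target. It is continuous because $\det A$ does not bubble.

Let $x\in H^2_\Gamma(\mathcal Z)$ be the pullback of the Chern class of the base-point line bundle, taken at a $G$-fixed base point and with trivial $T$-action. On types with $L_1L_2\cong\Delta$, it restricts to $U_1+U_2$.

**Extra data in Case II.** Choose a connected fixed surface $\Sigma$, a character $\chi$ of $G$, and a 2-dimensional representation $\varrho$ with $\det\varrho=\Delta|_\Sigma\otimes\chi$. Here $|_\Sigma$ denotes the representation on a fibre. In the applications, $\Sigma$ will be created by blowing up.

Let $H=\{(\chi(g),g)\}\subset\Gamma$, and let $z\in R$ be the Euler class of the character $t\chi^{-1}$.

Fix $k\ge0$. Call a type $(L_1,L_2)$ *relevant* if:

1. $L_1L_2\cong\Delta$ and $c_1(L_1)\cdot c_1(L_2)\le\kappa$;
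2. in Case II, $(L_1\oplus L_2\chi)|_\Sigma\cong\varrho$;
3. for some $i+j=k$, the classes $U^i\cap[\mathcal M(L_1)]\in H_*(\mathcal B(L_1))$ and $U^j\cap[\mathcal M(L_2)]\in H_*(\mathcal B(L_2))$ are both nonzero.

At a fixed point, $\Gamma$ acts on $E$ as on $L_1\oplus L_2t$. The off-diagonal parts of $\Phi_1$, $\Phi_2$ and $A$ lie in $W^+\otimes L_2t$, $W^+\otimes L_1t^{-1}$ and $T^*X\otimes L_1^{-1}L_2t$. Conjugating the second of these, we find that the moving part of the index is
$$N(L_1,L_2)=t\,\big[D(L_2)+D(L_1)^*-a(L_1^{-1}L_2)\big]+N_0. \tag{3}$$
Here $N_0$ is a virtual sum of nontrivial characters of $G$.

**Proposition 4.3.** *Suppose every relevant type has level zero and $\dim\mathcal M(L_1)+\dim\mathcal M(L_2)=2k$. Put*
$$I=\sum_{\text{relevant}}\pm\frac{\langle(U_1+U_2)^k,[\mathcal M(L_1)\times\mathcal M(L_2)]\rangle}{e(N(L_1,L_2))},$$
*with signs given by the orientation of the $U(2)$ determinant line. In Case I, $I$ is a polynomial. In Case II, $I$ has no pole along $z=0$.*

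*Proof.* Pull back the equivariant Thom class of $V$ to $\mathcal Z$. Take the part supported on $Z$ and multiply by $x^k$. This gives a class $\alpha\in H^*_{\Gamma,c}(\mathcal Z)$. Its restriction to $\mathcal W$ is $e(V/V^\Gamma)$ times the extension by zero of the Poincaré dual, in $\mathcal W^\circ$, of
$$x^k\cap[\mathcal M(L_1)\times\mathcal M(L_2)].$$

Suppose a type satisfies conditions 1 and 2 but not 3. Then each binomial term of this cycle bounds in $\mathcal B(L_1)\times\mathcal M(L_2)$ or in $\mathcal M(L_1)\times\mathcal B(L_2)$. Both lie in $\mathcal B_{12}$, because a nonzero harmonic spinor is nonzero on a dense set. By Lemma 4.2, we may choose $V$ so that $\alpha$ restricts to zero on all such $\mathcal W$.

Enlarge $V$ so that the compact sets $\mathcal W\cap Z$ of relevant type lie in $\mathcal Z^{reg}$.

We use the localization theorem for $K=H$ and $K=\Gamma$. Restriction to the $K$-fixed set is an isomorphism on $H^*_{\Gamma,c}$ after inverting the nonzero Euler classes of characters that are nontrivial on $K$. (Since $T$ acts semifreely, each stabilizer not containing $K$ is killed by such a character. Compact supports supply the required finiteness.)

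In Case II, each point of $\mathcal Z^H$ determines a unique action of $H$ on $E$. Along a convergent sequence these actions converge off a finite set. So the representation $E|_\Sigma$ is locally constant on $\mathcal Z^H$. Let $\mathcal Y\subset\mathcal Z^H$ be the open and closed set where it equals $\varrho$. The types in $\mathcal Y$ are exactly those satisfying conditions 1 and 2.

Localization for $H$ gives a class $\alpha'\in H^*_{\Gamma,c}(\mathcal Z)$ that restricts to $e_0\alpha$ on $\mathcal Y$ and to zero on $\mathcal Z^H\setminus\mathcal Y$. Here $e_0$ is a product of linear forms not proportional to $z$. In Case I, put $\alpha'=\alpha$ and $e_0=1$.

On $\mathcal Z^\Gamma$, the class $\alpha'$ is the sum of its relevant components, and these come from $H^*_{\Gamma,c}((\mathcal Z^{reg})^\Gamma)$. Apply localization for $\Gamma$ to both $\mathcal Z^{reg}$ and $\mathcal Z$. We obtain a product $e$ of nonzero Euler classes and a class $\beta\in H^*_{\Gamma,c}(\mathcal Z^{reg})$ that maps to $e\alpha'$ and restricts to $e$ times these components.

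The Atiyah–Bott formula on the manifold $\mathcal Z^{reg}$ gives $\int\beta=ee_0I$, since the factors $e(V/V^\Gamma)$ cancel. By Lemma 4.1, $e_0I\in R$. ∎

## 5. Proof of Theorem A

Take a counterexample with $b_1$ minimal. Only finitely many spin$^c$ structures have nonzero invariants. So there is a largest $h\ge1$ such that $U^h\cap[\mathcal M_{\mathfrak s}]\ne0$ in the homology of the configuration space, for some $\mathfrak s$. Let $\mathcal S$ be the finite set of such $\mathfrak s$.

Let $\gamma$ be a loop that is primitive in $H_1/\mathrm{Tors}$. Surgery on $\gamma$ gives a manifold $X'$ with the same $b^+$ and smaller $b_1$. By [OS1, Proposition 2.2],
$$SW_{X,\mathfrak s}(a\gamma)=\pm SW_{X',\mathfrak s'}(a).$$
By minimality, $SW_{X,\mathfrak s}$ therefore vanishes on all multiples of $U\gamma$. Hence every $\mathfrak s\in\mathcal S$ has dimension exactly $2h$ and has $SW_{X,\mathfrak s}(U^h)\ne0$.

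Choose $\mathfrak s\in\mathcal S$ whose real Chern class is a vertex of the convex hull of $c_1(\mathcal S)$. Let $\Delta$ be any torsion line bundle, and take $\kappa=0$ and $k=2h$.

For a relevant type, maximality of $h$ forces $i=j=h$. So both $\mathfrak s\otimes L_1$ and $\mathfrak s\otimes L_2$ lie in $\mathcal S$. Their Chern classes average to the chosen vertex, so $L_1$ and $L_2$ are torsion. The type therefore has level zero, and Proposition 4.3 applies.

The rank of (3) is
$$2\operatorname{ind}_{\mathbb C}D_{\mathfrak s}-(1-b_1+b^+)=2h.$$
So $e(N)=m^{2h}$, where $R=\mathbb Q[m]$.

All signs in $I$ agree. Indeed, the orientations defined by two reductions $L_1\oplus L_2\cong L_1'\oplus L_2'$ differ by the parity of $(c_1(L_1)-c_1(L_1'))^2$ [D, §3], which is zero here. The Dirac indices are also the same for all terms.

Put $s_L=SW_{X,\mathfrak s\otimes L}(U^h)$. Then
$$\binom{2h}{h}\,m^{-2h}\sum_{L_1L_2=\Delta}s_{L_1}s_{L_2}\in\mathbb Q[m],$$
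where the sum is over torsion bundles. Since $h\ge1$, the sum vanishes for every torsion $\Delta$.

Thus the nonzero element $\sum s_L[L]$ has square zero in the rational group ring of $\operatorname{Tors}H^2(X;\mathbb Z)$. That ring is a product of fields, so this is a contradiction. ∎

## 6. Actions of odd prime order

We now work in Case II. Condition 3 says that $L_1$ and $L_2$ are basic and $n(L_1)+n(L_2)\ge k$. Provided $\binom{k}{n(L_1)}\not\equiv0\pmod p$, the corresponding term of $I$ has a pole along $z=0$ of order
$$o(L_1,L_2)=\text{multiplicity of }\chi^{-1}\text{ in }D(L_2)+D(L_1)^*-a(L_1^{-1}L_2).$$

The exchange $\Phi_1\leftrightarrow\Phi_2$ belongs to a connected group $U(2)$ of symmetries of (1), so it preserves orientations. It also preserves $x$, and modulo gauge it inverts the $T$-action. Hence for $\chi=1$, the terms of $(L_1,L_2)$ and $(L_2,L_1)$ differ by $z\mapsto-z$.

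So under the hypotheses of Proposition 4.3, and with nonzero binomial coefficients, we have the following principle.

**(P)** *A positive maximum of $o$ over the relevant types cannot be attained by just one type. If $\chi=1$ and the maximum is even, it also cannot be attained by just one type and its transpose.*

**Creating a fixed surface.** At an isolated fixed point, choose oriented complex coordinates such that $G$ acts on $dz_1,dz_2$ by characters $\tau,\tau^q$, with $1\le q\le p-1$. For $i=1,\dots,q$, successively blow up the origin of the chart $(z_1,z_2/z_1^{i-1})$. This chart has characters $(\tau,\tau^{q-i+1})$.

The last exceptional curve $\Sigma$ is fixed pointwise. The total transforms $C_i$ of the exceptional curves satisfy $C_i\cdot C_j=-\delta_{ij}$. Near a generic point of $\Sigma$, each is defined by $z_1=0$. Hence $\mathcal O(-C_i)|_\Sigma=\tau$.

Near the original point, write $W^+=\lambda\otimes\Lambda^{0,\mathrm{even}}$ for a character $\lambda$. Extend $\mathfrak s$ over the blow-up by the same formula. Then $D$, $a$ and basicness are unchanged for bundles pulled back from $X$.

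**Theorem 6.1.** *In Case II, let $X$ be spin, and let $\mathfrak s$ be the spin structure with its unique lift of $G$. Let $P$ be the convex hull of the invariant classes $B$ with $SW(\mathfrak s\otimes B)\not\equiv0\pmod p$. Assume $P\neq\emptyset$, and let $b$ be the common value of $B^2$ given by Theorem A.*

*(a) Every basic $L$ has $c_1(L)^2\le b$. If equality holds, then $c_1(L)\in P$.*

*(b) Each vertex of $P$ has exactly one basic lift $L$, and $D(L)+D(L)^*=1+b^+$.*

*(c) For this $L$, the fibre of $W^+\otimes L$ at every isolated fixed point contains the trivial character.*

*Proof.* Let $b'$ be the largest value of $c_1(L)^2$ for basic $L$. By (F2), $b'\ge b$. Let $P'$ be the convex hull of the classes $c_1(L)$ attaining $b'$.

Twist $\mathfrak s$ by a basic lift of a vertex of $P'$. The new $\mathfrak s$ has formal dimension $d\ge0$. The parallelogram law, the vertex property and evenness of the intersection form give:

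$(*)$ If $L$ and $L^{-1}$ are both basic, then $L$ is a character or $c_1(L)^2\le-2$.

We take $\Delta$ trivial, and we may twist $\mathfrak s$ further by characters. In Steps 1–3 we take $\kappa=0$, and we blow up to create $\Sigma$ if necessary. By $(*)$ and (F3), every relevant type is then a pair of characters.

*Step 1: basic characters have $n=0$.* Otherwise, after twisting, the character $1$ is basic with $n(1)\ge1$. Blow up $n(1)-1$ free orbits, and extend $\mathfrak s$ with $c_1=3$ on each new exceptional sphere. Each orbit lowers $n(1)$ by one, so now $n(1)=1$.

Take $\chi=1$, $\varrho=1\oplus1$ and $k=2$. The only relevant type is $(1,1)$. It has $o=2$, and $\binom21\not\equiv0$. This contradicts (P).

*Step 2: only one character is basic.* Otherwise, since $p$ is odd, we can twist so that $\theta$ and $\theta^{-1}$ are basic for some $\theta\ne1$. Take $\chi=1$, $\varrho=\theta\oplus\theta^{-1}$ and $k=0$. The relevant types are $(\theta,\theta^{-1})$ and its transpose. They have $o=1+b^+$, which is even. This contradicts (P).

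*Step 3.* Normalize the basic character to be $1$. For any $\chi$, take $\varrho=1\oplus\chi$ and $k=0$. The only relevant type is $(1,1)$. By (P), every multiplicity in $D(1)+D(1)^*-(1+b^+)$ is at most zero. Their sum is $d\ge0$, so they all vanish and $d=0$.

Thus $b'=b$. By (F2), the chosen vertex has ordinary invariant nonzero mod $p$. So $P'=P$, which proves (a) and (b).

*Step 4.* Perform the blow-ups above at the given isolated fixed point. The fibre of $W^+$ there is $\lambda\oplus\lambda\tau^{-q-1}$. Suppose, contrary to (c), that $\lambda\notin\{1,\tau^{q+1}\}$. Take
$$\kappa=1,\qquad k=0,\qquad\chi=\tau^{-q-1},\qquad\varrho=\tau^{-1}\oplus\tau^{-q}.$$

By $(*)$, (F3) and Step 2, a relevant type $(L,L^{-1})$ has $L=1$ or $L=\mathcal O(\pm C_i)$. Condition 2 excludes $L=1$. It allows every $\mathcal O(C_i)$, and it allows the $\mathcal O(-C_i)$ exactly when $q=p-1$. All remaining types have level zero.

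By excision, changes of index may be computed holomorphically. In a complex model, $a(L)$ is the sum of the Dolbeault indices of $L$ and $L\otimes K$. Put $\tau_i=\tau^{q-i+1}$. Counting the jets lost at the $i$-th centre gives
$$D(\mathcal O(C_i))=D(1),\qquad D(\mathcal O(-C_i))=D(1)-\lambda,$$
$$a(\mathcal O(-2C_i))=a(1)-(1+\tau+\tau_i)-\tau\tau_i .$$
Since $\lambda\ne1$, both $\mathcal O(\pm C_i)$ have $n=0$ and are basic. By Step 3, $o(\mathcal O(C_i),\mathcal O(-C_i))$ is the multiplicity of $\tau^{q+1}$ in
$$1+\tau+\tau^{q-i+1}+\tau^{q-i+2}-\lambda .$$

If $q<p-1$, this multiplicity is $1$ for $i=1$ and $0$ for $i>1$. If $q=p-1$, then $\chi=1$, and it is $2$ for $i=1$ and $1$ for $i>1$. Both cases contradict (P). ∎

We next treat fixed surfaces, using three known facts. The first two concern prime order actions with nonempty fixed set on simply connected 4-manifolds.

* The first Betti number of the fixed set equals the number of cyclotomic summands of $H^2$ [E, Proposition 2.4].
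* A fixed surface is homologically essential unless it is the whole fixed set [E, Corollary 2.6].
* If $SW\ne0$, every essential embedded sphere has negative square [FS1].

**Lemma 6.2.** *In Theorem 6.1, let $L$ be the basic lift of a vertex $B$. Suppose every fixed surface $Y$ has $Y^2\le0$ and $B\cdot Y=0$. Then each $Y$ is either a torus of square zero, or a $(-2)$-sphere along which $W^+\otimes L$ contains the trivial character.*

*Proof.* Evaluate $a(1)-D(L)-D(L)^*=0$ at $g\ne1$ by the Atiyah–Singer fixed point formula. At a fixed component, let $g$ have eigenvalues $e^{\pm i\phi}$ on $W^+$ and $e^{iu}$ on $L$.

An isolated point contributes a multiple of $\cos\phi-\cos u$, which vanishes by (c). Writing $\gamma_Y$ for the genus, we are left with
$$\sum_Y\left(1-\gamma_Y+Y^2\,\frac{\sin^2\frac{u+\phi}2+\sin^2\frac{u-\phi}2}{2\sin^2\phi}\right)=0 .$$
In particular, the fixed set is not a single sphere of square zero. So all fixed spheres have $Y^2\le-2$.

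For $0\le l<p$, the average of $\sin^2(l\phi)/\sin^2\phi$ over $g\ne1$ is $l(p-l)/(p-1)$. This is at least $1$ when $l\neq0$. So the displayed fraction has average at least $\frac12$, with equality only if $e^{iu}=e^{\pm i\phi}$.

Each averaged summand is therefore at most zero, so each equals zero. This gives the stated possibilities. ∎

**Proof of Theorem B.** It suffices to exclude a homologically trivial element $g$ of prime order $p$. The case $p=2$ is [M, R], so let $p$ be odd.

The fixed set has Euler characteristic 24, and its surfaces are spheres of negative square. For K3 we have $P=\{0\}$. By charge conjugation, the unique basic lift of $0$ is the trivial bundle.

Along a fixed surface, $W^+$ has no trivial character. So Lemma 6.2 excludes fixed surfaces. By Theorem 6.1(c), $G$ acts trivially on $W^+$ at every fixed point, so the rotation angles there are $(\vartheta,-\vartheta)$. The $G$-signature theorem now gives
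$$-16=\sum\cot^2(\vartheta/2),$$
which is absurd. ∎

## 7. Proof of Theorem C

### 7.1 The manifolds

Write $K3=N\cup(T^3\times[0,1])\cup N$, where $N$ is the complement of a regular fibre neighbourhood in $E(1)$. The piece $N$ is simply connected and contains a $-E_8$ plumbing. So $\Lambda=H_2(T^3)=\langle e_1,e_2,e_3\rangle$ is a primitive isotropic sublattice, and
$$Q=\Lambda^\perp/\Lambda\cong2(-E_8).$$
The use of this lattice follows [CK2].

Fix $j\ge6$. For $i=1,2,3$ and $s=1,\dots,8$, put
$$v_{i,s}=e_i+105\,s\,e_{i+1}\quad(e_4=e_1),\qquad d_i=2^{j+i}.$$
Represent the 24 primitive classes $v_{i,s}$ by linear tori in distinct slices of $T^3\times[0,1]$. On each torus, perform knot surgery with the torus knot $T(2,2d_i+1)$. Call the result $X$.

Do the surgeries from left to right. A slab minus a neighbourhood of its torus is $T^2\times(\text{pair of pants})$. If the part to its left is simply connected, then $\pi_1(T^2)$ dies, hence so does the meridian of the knot, and hence the whole knot group. So the left part stays simply connected. At each stage, both the closed manifold and the complement of the next torus are simply connected.

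By the knot surgery theorem [FS2, Lecture 3], $X$ is homeomorphic to K3 and
$$\sum_BSW(\mathfrak s\otimes B)\,e^B=\pm\prod_{i,s}\ \sum_{|l|\le d_i}(-1)^le^{lv_{i,s}} .$$
The Newton polytope is the zonotope $P=\sum_{i,s}[-d_iv_{i,s},d_iv_{i,s}]$. Its generators are pairwise nonparallel, so every lattice point on an edge has $SW=\pm1$. We need two further properties.

**(Z1)** For each $i$, there are consecutive vertices $B_l=B_0+2d_i\sum_{s\le l}v_{i,s}$, for $0\le l\le8$. They lie on a 2-face parallel to $\langle e_i,e_{i+1}\rangle$.

**(Z2)** The vertices represent every nonzero class of $\Lambda/3\Lambda$.

To see (Z2), let $a,b\in\{0,\dots,8\}$. Maximize the functional $f$ with
$$f(e_3)=1,\qquad f(e_2)=-105(b+\tfrac12),\qquad f(e_1)=-105(a+\tfrac12)f(e_2).$$
The resulting vertex is congruent mod 3 to $-(8-2a)d_1e_1+(8-2b)d_2e_2+8d_3e_3$. Now change sign and permute the indices cyclically.

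A diffeomorphism preserves $P$. The edge vectors $\pm2d_iv_{i,s}$ have divisibility $2d_i$, so different values of $j$ give different manifolds.

For the same reason, a self-diffeomorphism preserves each set $\{\pm v_{i,s}\}_s$. It therefore preserves the coordinate planes and axes of $\Lambda$, and it acts on $\Lambda$ by $\pm1$. An action by $-1$ would reverse the orientation of $H^+$, which contradicts $SW(-B)=SW(B)\ne0$. **So every self-diffeomorphism fixes $\Lambda$ pointwise.**

### 7.2 A lattice inequality

Suppose $G=\langle g\rangle$ has prime order $p$ and acts effectively on $X$. The invariant part of $M=H^2(X;\mathbb Z)$ is nondegenerate and contains $\Lambda$. So $G$ acts trivially on $H^+$.

If $p=2$, Bryan's theorem [Br] says that $g$ lifts to an involution of the spin structure and has exactly eight fixed points.

If $p$ is odd, there is a fixed point because $p\nmid16$. We claim that every fixed surface $Y$ is orthogonal to $\Lambda$.

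Smith theory bounds the total Betti number of the fixed set by 24, so $\sum2\gamma_Y\le22$. Add a trivial handle to $Y$ and apply the adjunction inequality ([OS2] for negative squares). This gives $2|B\cdot Y|+Y^2\le2\gamma_Y$ for each vertex $B$. The $G$-signature theorem, averaged over $G\setminus\{1\}$, gives
$$-22\le\tfrac{p+1}3\Big(24+\sum Y^2\Big).$$
Hence $\sum Y^2\ge-41$, each $Y^2\ge-63$, and $|B\cdot Y|\le42$. But $B$ is divisible by 128, so $B\cdot Y=0$, which proves the claim.

It follows that $Y^2\le0$, so Lemma 6.2 applies to every vertex.

For any $p$, let $w_c(L)\in\mathbb F_p$ be the weight of $L$ at a fixed component $c$. The differences $w_c-w_{c'}$ do not depend on the lift, and they define linear functionals on $\Lambda/p\Lambda$. Let $\rho$ be the dimension of their span, as $c,c'$ range over the components that are not tori. Such components exist, because $a(1)$ has trace 4 and tori contribute nothing to it.

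Put $\nu=22-\operatorname{rank}M^G$ and $Q_0=(\Lambda^\perp\cap M^G)/\Lambda$. Then $Q_0$ is an even definite lattice of rank $16-\nu$.

**Lemma 7.1.** *We have $(p-1)(6-2\rho)\le\nu\le16$. If the first inequality is an equality, then $Q_0$ is unimodular.*

*Proof.* Suppose there are $f$ fixed tori. Localized at $p$, the module $M$ has $2f$ cyclotomic summands and, say, $h$ regular summands. So $\nu=(p-1)(h+2f)$ and $|\operatorname{disc}M^G|=p^h$.

The classes $B\in\Lambda/p\Lambda$ with equal weights at all components form a subspace of dimension at least $3-\rho-f$. Such a $B$ has a lift that is equivariantly trivial near the fixed set. So $B$ is dual to an invariant surface on which $G$ acts freely, and hence $B\cdot M^G\subset p\mathbb Z$.

The image of $M^G$ in $\Lambda^*$ therefore has index $J\ge p^{3-\rho-f}$. The lemma follows from
$$p^h=J^2\,|\operatorname{disc}Q_0|. \tag{4}$$
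∎

### 7.3 The case $p=2$

A lift of $B\in\Lambda$ has Dirac index of rank 2, and its trace is a sum of eight terms $\pm\frac14$. If $SW(B)$ is odd, Fang's theorem [Fa] says that some character has multiplicity at least 2 in this index. So the eight signs agree.

Apply this to adjacent lattice points on the edges of $P$. It shows that every $v_{i,s}$ has equal weights at the eight points. These vectors span $\Lambda/2\Lambda$, so $\rho=0$.

The Lefschetz formula gives $\nu=8$, so $h=8$ in (4). Also $J=8$, since the image of $M^G$ contains $2\Lambda^*$. Since $H^1(G;\Lambda)=0$, we have $Q_0=Q^G$. Thus $\operatorname{disc}Q^G=4$, which means that $1+g$ has rank 2 on $Q/2Q$.

If $g$ exchanged the two copies of $E_8$, this rank would be 8. So $g$ preserves each copy.

For every class $y$, the number $y\cdot gy$ is even. Indeed, represent $y$ by a generic surface avoiding the fixed points; then $g$ pairs off its intersections with its image. So the form $y\cdot(1+g)y'$ is alternating mod 2, and the rank of $1+g$ on each copy is even.

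Hence $g\equiv1\pmod2$ on one copy. That copy splits into eigenlattices, so $g=\pm1$ there by indecomposability. The trace of $g$ on $Q$ is zero, so $g=\mp1$ on the other copy. Then the rank is 0, a contradiction.

### 7.4 The case $p\ge5$

Let $c$ be a non-torus component, and let $\pm\epsilon_c$ be the weights of $W^+$ there. By Theorem 6.1 and Lemma 6.2, the basic lift $L$ of every vertex satisfies
$$w_c(L)=\pm\epsilon_c. \tag{5}$$
This also holds for $p=3$. So each functional $w_c-w_{c'}$ takes at most four values on the vertices.

Let $f$ be a nonzero functional on $\Lambda/p\Lambda$. Along (Z1), its values are
$$\text{const}+2d_i\Big(l\,f(e_i)+105\,\tfrac{l(l+1)}2f(e_{i+1})\Big),\qquad0\le l\le8 .$$
For $p=5,7$ and suitable $i$, this is nonconstant and linear in $l$. For $p\ge11$ and suitable $i$, it is quadratic in $l$. In both cases it takes at least five values.

Hence $\rho=0$, and Lemma 7.1 gives $24\le\nu\le16$, a contradiction.

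### 7.5 The case $p=3$

Suppose $\epsilon_c=0\ne\epsilon_{c'}$ for two non-torus components. By (5) and (Z2), the functional $w_c-w_{c'}$ would be nonzero on every nonzero vector of $\Lambda/3\Lambda$. This is impossible, so there are two cases.

*All $\epsilon_c$ vanish.* Then $\rho=0$, and all non-torus components are points. Each contributes $\frac23$ to the trace of $a(1)$, so there are six of them. The Lefschetz formula gives $\nu=12$. By Lemma 7.1, $Q_0$ is even, definite and unimodular of rank 4. No such lattice exists.

*No $\epsilon_c$ vanishes.* By (5) and (Z2), no class in $\Lambda$ has three different weights on non-torus components. So, for fixed $c'$, the functionals $w_c-w_{c'}$ include at most one nonzero functional $\ell$. In particular $\rho\le1$.

A point now contributes $\frac13$ to the trace of $a(1)$, and a $(-2)$-sphere contributes $-\frac13$. If there are $s$ spheres, there are $12+s$ points, and the Lefschetz formula gives $\nu=8-2s$. Lemma 7.1 forces $s=0$ and $\rho=1$.

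For a lift $L$ of a class in $\Lambda$, the fixed point formulas read
$$\operatorname{tr}_gD(L)=-\tfrac13\sum_c\zeta^{w_c(L)},\qquad\operatorname{tr}_ga(L)=\tfrac13\sum_c\zeta^{w_c(L)}.$$
Here $\zeta=e^{2\pi i/3}$, and the sums run over the twelve points. The ranks of $D(L)$ and $a(L)$ are 2 and 4. So if $n_0$ of the weights vanish, then
$$n(L)=-n_0/3,\qquad\dim a(L)^G=n_0/3 . \tag{6}$$

Choose $i$ with $\ell(e_i)\ne0$. By (Z1), there are a vertex $B$ and a neighbouring lattice point $B'=B+v_{i,s}$ on an edge, with $\ell(B)=\ell(e_i)$. Then $\ell(B')=-\ell(B)\neq0$.

By (F2), $B$ and $B'$ have basic lifts $L$ and $L'$. By (6), these lifts have no zero weight. Each has two distinct weights, so this condition determines it. Since $\ell(B')=-\ell(B)$, the weights of $L$ and $L'$ are opposite at every point.

Create $\Sigma$ by blowing up, and take
$$\Delta=LL',\qquad\kappa=k=0,\qquad\chi=1,\qquad\varrho=(L\oplus L')|_\Sigma .$$
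Let a relevant type lie over classes $B_1,B_2$ of $X$. Then $(B_1+B_2)^2=0$, and $B_1^2,B_2^2\le0$ by Theorem 6.1(a). So $B_1\cdot B_2\ge0$.

Condition 1 now forces the exceptional parts to vanish and $B_1^2=B_2^2=0$. Hence $B_1,B_2\in P$. Their sum is $B+B'$, so $\{B_1,B_2\}=\{B,B'\}$.

The relevant types are therefore $(L,L')$ and its transpose, both of level zero. By (6), they have $o=2+2-0=4$. This contradicts (P).

So $X$ has no diffeomorphism of prime order. Isometry groups of closed manifolds are compact Lie groups, so every metric on $X$ has trivial isometry group. This proves Theorem C. ∎
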